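\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\gh}{\widehat{\mathfrak{g}}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\Zl}{\overline{\mathbb{Z}}_{\ell}}
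\newcommand{\Fl}{\overline{\mathbb{F}}_{\ell}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}

\title{Cyclic covers and the multiplicities of cusp forms of Iwahori level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split adjoint group over a function field whose characteristic is not too small, and let $\sigma$ be an irreducible Langlands parameter with unipotent local monodromy. We prove that the generic member of the packet of $\sigma$ is cuspidal, with the multiplicity predicted by Arthur, and that the corresponding space of cusp forms of Iwahori level has the predicted dimension. No further hypothesis is made on the image of $\sigma$, so endoscopic parameters are included. The proof reduces to the everywhere unramified case by Smith theory for ramified cyclic covers, and then isolates $\sigma$ by a congruence modulo a second prime.
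\end{abstract}

\maketitle

\section{Introduction}

For $\GL_n$ over a function field, the Langlands correspondence of Drinfeld and L.~Lafforgue \cite{LL} is a bijection. For a general reductive group, V.~Lafforgue \cite{VL} used the cohomology of shtukas to decompose the space of cusp forms according to Langlands parameters. His construction does not say which summands are nonzero or how large they are. The expected answer is Arthur's multiplicity formula; see \cite{Art}, \cite[\S12.2.3]{VL} and \cite{LZ}. At parahoric level, Salmon \cite{Sal} found a necessary condition for a parameter to occur: its local monodromy is unipotent, and is bounded in terms of a two-sided cell. In this paper we start from a parameter with unipotent monodromy and count the cusp forms attached to it.

Let $X$ be a smooth projective geometrically connected curve over $\F_q$, with function field $F$ of characteristic $p$. Let $D$ be a finite set of places and put $U=X\setminus D$. Let $G$ be a split semisimple adjoint group, so that $\Gh$ is simply connected. We assume that $p$ satisfies the hypotheses of \cite[\S14.4.1, \S D.1.1]{AGKRRV}, which exclude finitely many primes for each $G$.

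A parameter $\sigma\colon\pi_1(U)\to\Gh(\Ql)$ is \emph{irreducible} if its image lies in no proper parabolic subgroup. Its centralizer $S_\sigma$ is then finite. We call $\sigma$ \emph{semistable} if all inertia groups act unipotently. Let $[\sigma]$ be the finite set of conjugacy classes of parameters with the same semisimple Frobenius classes as $\sigma$. Such parameters need not be conjugate to $\sigma$; compare \cite{La}.

At a place $v$, let $s_v$ be the semisimple part of the image of a geometric Frobenius, and let $N_v\in\gh$ be the logarithm of the monodromy. Put
\[
Y_v(\sigma)=\{\text{Borel subgroups }B\subset\Gh : s_v\in B,\ N_v\in\operatorname{Lie}B\}.
\]
The unramified principal series of $G(F_v)$ with parameter $s_v$ has a unique irreducible subquotient $\pi_v(\sigma)$ whose Iwahori invariants contain the sign character of the finite Hecke algebra. It is the generic subquotient \cite{BMo}. For $v\notin D$ it is the whole principal series. Put $\pi(\sigma)=\bigotimes'_v\pi_v(\sigma)$.

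\begin{theorem}\label{thm:main}
Let $\sigma$ be an irreducible semistable parameter on $U$.
\begin{enumerate}
\item The representation $\pi(\sigma)$ occurs in the space of cusp forms on $G$, with multiplicity equal to the cardinality of $[\sigma]$.
\item The space of cusp forms which have Iwahori level at $D$, are unramified on $U$, and have the Hecke eigenvalues of $\sigma$, has dimension
\[
\sum_{\rho\in[\sigma]}\frac{1}{|S_\rho|}\sum_{z\in S_\rho}\ \prod_{v\in D}\chi\bigl(Y_v(\rho)^z\bigr),
\]
where $\chi$ is the topological Euler characteristic.
\end{enumerate}
\end{theorem}

Part (1) is Arthur's formula for the generic member of the packet. In terms of the Kazhdan--Lusztig classification \cite{KL}, Arthur's formula predicts that $\rho$ contributes $\bigl(\bigotimes_{v\in D}H_*(Y_v(\rho))\bigr)^{S_\rho}$ to the forms of Iwahori level. Part (2) confirms the resulting total dimension. We do not determine the multiplicities of the non-generic members one at a time, and we do not treat non-tempered parameters.

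The terms with $z$ noncentral are the endoscopic terms. For example, let $G=\mathrm{SO}_5$ and let $\sigma$ be a sum of two distinct irreducible $\mathrm{SL}_2$-parameters which have the same Steinberg local parameter at each of $k$ places. Then $Y_v(\sigma)$ is the disjoint union of $\mathbb{P}^1$ and two points, and the dimension is $(4^k+2^k)/2$. The two members of each local packet have Iwahori invariants of dimensions $3$ and $1$, and this number is obtained by choosing the second member at an even number of places.

The case $D=\varnothing$ is our starting point. It follows from the theorem of Gaitsgory and Raskin \cite{GR}, together with the recent preprints \cite{GLR} and \cite{OA1}; the statement we use is Theorem~\ref{thm:unramified}. This is the only place where the hypothesis on $p$ enters. Earlier, B\"ockle, Harris, Khare and Thorne \cite{BHKT} proved potential automorphy for unramified Zariski dense parameters. Hecke eigensheaves for $\mathrm{SL}_n$ with Zariski dense semistable eigenvalue are constructed in \cite{OA2}. We do not use any ramified form of the geometric Langlands correspondence.

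The proof involves two auxiliary primes. After a constant field extension, $X$ has a cyclic cover $X'$ of degree $m=\ell^i$ which is totally ramified along $D$. Equivariant bundles on $X'$ are parahoric bundles on $X$. Smith theory and the unramified theorem for $X'$ therefore give a weighted count of the forms of parahoric level which are congruent to $\sigma$ modulo $\ell$. This count is a polynomial in $m$. Its leading coefficient concerns Iwahori level, and its value at $m=-1$ concerns generic representations.

It remains to separate $\sigma$ from the other parameters in its congruence class. The Taylor--Wiles method would require hypotheses on the image of $\sigma$. Instead we arrange that an automorphism of the constant field, of large prime order $r$, permutes all the unwanted parameters freely. This proves the formula modulo $r$, and we let $r$ vary.

Several ingredients are borrowed. Smith theory for automorphic forms is due to Treumann and Venkatesh \cite{TV}, and was applied to base change over function fields by Feng \cite{Fe}. The local counterpart of our fixed point set appears in the work of Riche and Williamson \cite{RW}. Comparing monodromy of $\ell$-power order with unipotent monodromy is the idea of Taylor's Ihara avoidance \cite{Ta}, and the complexes with which we do so are variants of those in \cite{Zhu}. The operators of section~\ref{sec:constant} are modelled on the averaging functors of \cite{FGV}.

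Section~\ref{sec:parameters} collects known results and states the polynomial identity. Section~\ref{sec:constant} controls multiplicities modulo $r$ under constant field extension, and section~\ref{sec:congruences} produces the free action. Sections~\ref{sec:smith} and~\ref{sec:galois} count the forms and the parameters in a congruence class. Section~\ref{sec:consequences} deduces Theorem~\ref{thm:main}.

\section{Semistable parameters and forms of parahoric level}\label{sec:parameters}

We write $X_n$ and $U_n$ for the base changes to $\F_{q^n}$, and $\overline U$ for the base change to $\overline{\F}_q$. Fix $\sqrt q\in\overline{\mathbb{Q}}$. A place $\lambda$ of $\overline{\mathbb{Q}}$ above $\ell\neq p$ determines a coefficient field $\Ql$. A \emph{parameter} on $U_n$ is a continuous homomorphism $\rho$ from the Weil group of $U_n$ to $\Gh(\Ql)$, defined over a finite extension of $\mathbb{Q}_\ell$, whose image has reductive Zariski closure. Parameters are counted up to conjugacy. For a representation $V$ of $\Gh$, let $V_\rho$ be the associated local system. A parameter is irreducible if and only if $\gh_\rho$ has no invariants. Semistable parameters are tame.

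Let $\rho$ be irreducible, with arithmetic and geometric monodromy groups $H\supset H^{\mathrm{geo}}$. The identity component of $H^{\mathrm{geo}}$ is semisimple \cite[1.3.9]{De2} and $H/H^{\mathrm{geo}}$ is commutative. So the connected center of $H^\circ$ commutes with $H$, and is trivial. Hence $H/H^{\mathrm{geo}}$ is finite and $\rho$ extends to the fundamental group. By \cite{LL}, each representation of $H$ gives a local system which is pure of weight $0$. Deligne's theorems \cite[1.8.4, 3.3.5]{De2} then give the following.
\begin{itemize}
\item[(W1)] The first cohomology of the fundamental group with coefficients in $\gh_\rho$ vanishes.
\item[(W2)] $H^2(F_v,\gh_\rho)=0$ for every $v$.
\item[(W3)] If $\rho$ is semistable, then $\operatorname{ad}N_v$ maps the $1$-eigenspace of $s_v$ onto its $q_v^{-1}$-eigenspace, both in $\gh$ and in $\operatorname{Lie}H$.
\end{itemize}

From now on $\sigma$ is a fixed irreducible semistable parameter on $U$, with monodromy groups $H$ and $H^{\mathrm{geo}}$. Its restriction to $U_n$ is denoted $\sigma_n$. All members of $[\sigma]$ are irreducible and semistable, since these properties can be read off from traces. Fix a lift $\Fr$ of the geometric Frobenius of $\F_q$ to the Weil group of $U$. For a homomorphism $\phi\colon H^{\mathrm{geo}}\to\Gh$, with centralizer $Z_\phi$, put
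\[
C_\phi=\{g\in\Gh: g\phi(h)g^{-1}=\phi(\sigma(\Fr)h\sigma(\Fr)^{-1})\text{ for all }h\in H^{\mathrm{geo}}\}.
\]

\begin{lemma}\label{lem:rigid}
\begin{enumerate}
\item There is a finite set of homomorphisms $\phi$ with the following property. If $\rho$ is a parameter on some $U_n$ and $V_\rho|_{\overline U}\cong V_\sigma|_{\overline U}$ for every fundamental representation $V$, then $\rho|_{\overline U}$ is conjugate to one of the $\phi\circ\sigma|_{\overline U}$.
\item The elements of $C_\phi$ without nonzero fixed vectors in $\operatorname{Lie}Z_\phi$ form finitely many $Z_\phi$-conjugacy classes.
\item There are only finitely many irreducible semistable parameters on $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $\rho|_{\overline U}$ is the conjugate of $\sigma|_{\overline U}$ by an element of the variety $\{g\in\prod_V\GL(V):gH^{\mathrm{geo}}g^{-1}\subset\Gh\}$. Homomorphisms from a reductive group are rigid in characteristic zero, so each connected component of this variety gives one $\Gh$-conjugacy class of homomorphisms $\phi$. In (2), $C_\phi$ is empty or a coset of $Z_\phi$, and the classes in question are open in it. Finally, there are finitely many irreducible tame local systems of given rank on $U$, up to twisting by characters of the constant field \cite{LL,EK}. So (3) follows from (1) and (2), applied to finitely many $\sigma$.
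\end{proof}

Let $T$ be a split maximal torus of $G$, with cocharacter lattice $\Lambda$, Weyl group $W$ and simple roots $\Delta$. A subset $J\subset\Delta$ defines a subgroup $W_J\subset W$, a parabolic $\widehat P_J\subset\Gh$ with Levi $\widehat L_J$, and a parahoric subgroup of $G(O_v)$ with Weyl group $W_J$. For a tuple $\mathbf J=(J_v)_{v\in D}$, let $K_{\mathbf J}$ be the level given by these parahorics along $D$ and by $G(O_w)$ at the other places. Let $A_{\mathbf J}(n)$ be the space of cusp forms of this level on $X_n$. We only use $n$ prime to the degrees of the places in $D$, so that $D$ is also a set of places of $X_n$. By \cite{VL} and \cite[Theorem~1.1]{Sal}, there is a canonical decomposition
\begin{equation}\label{eq:decomposition}
A_{\mathbf J}(n)=\bigoplus_\rho A_{\mathbf J}(n)_\rho
\end{equation}
over semistable parameters on $U_n$. The spherical Hecke operators act on each summand through the Frobenius classes of $\rho$. The same holds for Levi subgroups of $G$, with central character of finite order.

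We use two further standard facts. The first follows from Harder's finiteness theorem \cite{Ha} and the decomposition by cuspidal support \cite[II.2.4]{MW}.
\begin{itemize}
\item[(E)] For each $n$ and each level which is parahoric along $D$ and $G(O_w)$ elsewhere, there are finitely many pairs $(\widehat M,\rho_M)$ of a proper Levi subgroup and a semistable parameter $\pi_1(U_n)\to\widehat M(\Ql)$, with the following property. A spherical Hecke operator which vanishes on all the parameters $\rho_M\cdot z^{\deg}$, for $z\in Z(\widehat M)^\circ$, sends every compactly supported automorphic function to a cusp form.
\item[(P)] If the Weyl groups of two parahoric subgroups of $G(F_v)$ are conjugate in $\Lambda\rtimes W$, then their functors of invariants on smooth representations in characteristic zero are isomorphic.
\end{itemize}
For (P), take both parahorics standard and choose $w$ carrying the simple roots of one to those of the other. The invertible element $T_w$ of the Iwahori--Hecke algebra conjugates the two idempotents.

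Here is the input from the unramified theory.

\begin{theorem}[\cite{GR,GLR,OA1}]\label{thm:unramified}
Let $X'$ be a smooth projective geometrically connected curve over a finite field of characteristic $p$. To each irreducible parameter $\rho$ on $X'$ one can attach an everywhere unramified compactly supported automorphic function $f_\rho$, such that:
\begin{enumerate}
\item the $f_{\rho'}$ with $\rho'\in[\rho]$ form a basis of the generalized Hecke eigenspace of $\rho$;
\item $\theta^*f_\rho=f_{\theta^*\rho}$ for every automorphism $\theta$ of $X'$ over the finite field.
\end{enumerate}
\end{theorem}

\begin{proof}
Gaitsgory and Raskin \cite[\S0.2]{GR} identify the compactly supported automorphic functions with the sections of the dualizing complex $\omega$ on a union of components of the stack of arithmetic local systems. The identification respects the excursion algebra and the Hecke operators. By \cite{OA1}, which proves \cite[Conjecture~1.3.10]{GR}, all components occur. An irreducible $\rho$ forms a component $\mathrm{pt}/S_\rho$ \cite[\S24.1]{AGKRRV}, which contributes a line.

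By the main theorem of \cite{GLR}, the vacuum Poincar\'e series corresponds to the image of $1$ under the canonical map $\cO\to\omega$. This map is an isomorphism on $\mathrm{pt}/S_\rho$. So the $\rho$-component $f_\rho$ of the Poincar\'e series spans the line. As $G$ is adjoint, the Poincar\'e series is defined using only the canonical bundle and an additive character of the finite field. It is therefore invariant under $\theta$, which gives (2).
\end{proof}

We now introduce the numbers to be compared. For an irreducible semistable $\rho$, let $Y_{v,J}(\rho)$ be the variety of conjugates $P$ of $\widehat P_J$ such that $s_v\in P$ and $N_v$ lies in the nilradical of $\operatorname{Lie}P$. Thus $Y_{v,\varnothing}=Y_v$.

\begin{definition}
Put
\[
d_{\mathbf J}(n)=\sum_{\rho\in[\sigma_n]}\dim A_{\mathbf J}(n)_\rho,\qquad
e_{\mathbf J}(\rho)=\frac1{|S_\rho|}\sum_{z\in S_\rho}\prod_{v\in D}\chi\bigl(Y_{v,J_v}(\rho)^z\bigr).
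\]
We abbreviate $d_{\mathbf J}=d_{\mathbf J}(1)$ and $e_{\mathbf J}=\sum_{\rho\in[\sigma]}e_{\mathbf J}(\rho)$.
\end{definition}

The number $e_{\mathbf J}(\rho)$ is an integer, being the Euler characteristic of a quotient by $S_\rho$.

We will need to change $\lambda$. By Drinfeld's theorem \cite{Dr}, the pro-semisimple completion of $\pi_1(U)$, with its Frobenius classes, is defined over $\overline{\mathbb{Q}}$ and is independent of $\lambda$. So the irreducible parameters for different $\lambda$ are in bijection, and companions have the same monodromy group inside $\Gh$.

\begin{lemma}\label{lem:independent}
Semistability and the numbers $d_{\mathbf J}(n)$ and $e_{\mathbf J}$ do not depend on $\lambda$.
\end{lemma}

\begin{proof}
The number $d_{\mathbf J}(n)$ is the dimension of a Hecke eigenspace defined over $\overline{\mathbb{Q}}$. By \cite[Th\'eor\`eme~9.8]{De1}, for every representation of $H$ the semisimplified local representations are independent of $\lambda$. Hence so are semistability and the $H$-conjugacy class of $s_v$. By (W3), $N_v$ lies in the open orbit of $Z_H(s_v)$ on the relevant eigenspace of $\operatorname{Lie}H$. So the pair $(s_v,N_v)$ is independent of $\lambda$ up to conjugation by $H$, which commutes with $S_\sigma$. The same argument applies to each $\rho\in[\sigma]$.
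\end{proof}

Fix representatives for the subsets $J\subset\Delta$ up to conjugacy of $W_J$, and write $\sum'$ for sums over representatives. The corresponding characters $\Ind_{W_J}^W1$ are linearly independent. Let $m$ be a power of a prime not dividing $|W|$. Taking invariants under a subgroup of $W$ commutes with reduction modulo $m$. So the stabilizers in $\Lambda/m\Lambda$ are parabolic, and the permutation character is $w\mapsto m^{\operatorname{rk}\Lambda^w}$. By interpolation there are unique $a_J\in\mathbb{Q}[t]$ with
\begin{equation}\label{eq:aJ}
t^{\operatorname{rk}\Lambda^w}={\sum_J}'a_J(t)\,(\Ind_{W_J}^W1)(w)\qquad(w\in W);
\end{equation}
compare \cite{So}. The number of orbits with stabilizer conjugate to $W_J$ is $a_J(m)$, both in $\Lambda/m\Lambda\cong T[m]$ and in $\widehat T[m]$. The centralizer of an element of such an orbit is a Levi subgroup of type $J$. We have $\deg a_J\le|\Delta|-|J|$, with equality for $J=\varnothing$. Put $a_{\mathbf J}=\prod_va_{J_v}$.

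\begin{theorem}\label{thm:polynomial}
If $|D|\ge2$, then $\sum'_{\mathbf J}a_{\mathbf J}(t)\,d_{\mathbf J}=\sum'_{\mathbf J}a_{\mathbf J}(t)\,e_{\mathbf J}$ in $\mathbb{Q}[t]$.
\end{theorem}

We assume $|D|\ge2$ until this is proved in section~\ref{sec:consequences}. Fix an integer $M$ divisible by $|H/H^{\mathrm{geo}}|$, by the degrees of the places $v\in D$, and by the number of components of the Zariski closure of $\langle s_v\rangle$ for each $v\in D$. If $n\equiv1\pmod M$, then $s_v$ and $s_v^n$ generate the same algebraic group, and restriction to $U_n$ does not change monodromy groups. Hence
\begin{equation}\label{eq:eJn}
e_{\mathbf J}(\rho|_{U_n})=e_{\mathbf J}(\rho)\qquad(\rho\in[\sigma]).
\end{equation}

\section{Multiplicities under extension of the constant field}\label{sec:constant}

In this section $\lambda$ is fixed. A \emph{Lefschetz function} is a finite sum $n\mapsto\sum_ic_i\gamma_i^n$ with $c_i\in\Ql$ and $\gamma_i\in\Ql^\times$.

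\begin{proposition}\label{prop:lefschetz}
For each $\mathbf J$ there are Lefschetz functions $c$ and $c'$, with $c(1)\neq0$, such that $c(n)d_{\mathbf J}(n)=c'(n)$ for all $n\equiv1\pmod M$.
\end{proposition}

\begin{proof}
We write a multiple of the projector onto the eigenspace of $\sigma_n$ by a formula which does not depend on $n$.

Consider the pairs $(V,\tau)$ where $V$ is a fundamental representation or $\gh$, and $\tau$ is an irreducible constituent of $V_\sigma$. Add the pair $(\gh,1)$ to this finite list. Let $\rho$ be a semistable parameter on $U_n$. For each pair, let $\alpha_i$ and $\beta_i$ be the eigenvalues of $\Fr^n$ on $H^1_c$ and $H^2_c$ of $\overline U$ with coefficients in $V_\rho\otimes\tau^\vee(1)$. The group $H^2_c$ is the space of geometric coinvariants of $V_\rho\otimes\tau^\vee$. By tameness, the difference $h^1_c-h^2_c=\nu\ge0$ does not depend on $\rho$ or $n$. Let $b$ be the value of $h^2_c$ for $\sigma$. By the trace formula,
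\[
\sum_i\beta_i^j-\sum_i\alpha_i^j=\sum_{x\in U(\F_{q^{nj}})}\tr(\Fr_x,V_\rho)\tr(\Fr_x,\tau^\vee(1)).
\]
The right side is the value at $\rho$ of a spherical Hecke operator $p_j(V,\tau)$ on $X_n$.

For every symmetric polynomial $g$ in $b$ variables, there is a polynomial in the $p_j$, independent of $n$, whose value at $\rho$ is
\begin{equation}\label{eq:hook}
0\quad\text{if }h^2_c<b,\qquad g(\beta)\prod_{i,i'}(\beta_i-\alpha_{i'})\quad\text{if }h^2_c=b.
\end{equation}
Indeed, for the Schur polynomial $g=s_\mu$, take the supersymmetric Schur function of the partition $(\nu+b+\mu_1,\dots,\nu+b+\mu_b)$, and apply the vanishing and factorization theorems of \cite{BR}.

Suppose that $h^2_c\ge b$ for every pair. The geometric constituents of a given $\tau$ are permuted transitively by $\Fr^n$, because $n\equiv1\pmod M$. So they all have the same multiplicity in $V_\rho|_{\overline U}$, and the inequality says that this is at least their multiplicity in $V_\sigma|_{\overline U}$. Comparing ranks gives $V_\rho|_{\overline U}\cong V_\sigma|_{\overline U}$. In particular $h^2_c=b$ for every pair.

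For such a $\rho$, let $\beta(\rho)$ be the tuple of characteristic polynomials of $\Fr^n$ on the groups $H^2_c$. Each $\tau$ is induced from a geometrically irreducible local system over a constant field extension. So by Clifford theory $\beta(\rho)$ determines the local systems $V_\rho$ on $U_n$. Conjugate $\rho$ so that $\rho|_{\overline U}=\phi\circ\sigma|_{\overline U}$, as in Lemma~\ref{lem:rigid}. Since $\sigma(\Fr)^{n-1}\in H^{\mathrm{geo}}$, we can form
\[
g_\rho=\phi(\sigma(\Fr)^{n-1})^{-1}\rho(\Fr^n)\in C_\phi.
\]
The action of $\Fr^n$ on the coinvariants is that of $g_\rho\otimes\sigma(\Fr)$. In particular $\beta(\sigma_n)=\beta(\sigma)$. Let $\delta(\rho)=\prod_i(1-\beta_i)$ for the pair $(\gh,1)$. Then $\delta(\sigma)\ne0$. By Lemma~\ref{lem:rigid}(2), if $\delta(\rho)\neq0$ then $\beta(\rho)$ lies in a finite set which is independent of $n$.

Choose a polynomial in the coefficients of $\beta(\rho)$ which is divisible by $\delta$, equals $1$ at $\beta(\sigma)$, and vanishes on the rest of this finite set. Taking sums of products of the operators \eqref{eq:hook} over all pairs, we obtain a polynomial $\Theta$ in the $p_j(V,\tau)$, independent of $n$, which vanishes on every semistable parameter outside $[\sigma_n]$. Its value on $[\sigma_n]$ is
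\[
c_0(n)=\prod_{(V,\tau)}\prod_{i,i'}(\beta_i-\alpha_{i'}^n),
\]
where $\alpha_{i'}$ and $\beta_i$ now refer to $\sigma$ on $U$. These have different weights, so $c_0(1)\ne0$. By (E), $\Theta$ sends compactly supported functions to cusp forms. Its trace on them is therefore $c_0(n)d_{\mathbf J}(n)$.

We compute this trace geometrically. Let $\Bun_{\mathbf J}$ be the stack of $G$-bundles on $X$ with parabolic reductions of type $\mathbf J$ along $D$. On its Hecke stack with $j$ legs in $U$, take the Satake sheaf of $V^{\boxtimes j}$ \cite[Th\'eor\`eme~1.17]{VL}, tensored with $\tau^\vee(1)^{\boxtimes j}$. Its direct image with compact supports on $\Bun_{\mathbf J}\times\Bun_{\mathbf J}$ carries an action of the cyclic permutation $\varsigma$ of the legs. The fixed points of $\varsigma\Fr^n$ on $U^j$ are the points of $U(\F_{q^{nj}})$. So by fusion and the trace formula, the trace function of $\varsigma\Fr^n$ is the kernel of $p_j(V,\tau)$, up to a sign depending only on $V$ and $j$. Decomposing under $\varsigma$ and convolving, we see that the kernel of $\Theta$ is a fixed linear combination of trace functions of constructible Weil complexes.

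All cusp forms of level $K_{\mathbf J}$, for all $n$, are supported on one open substack of finite type of $\Bun_{\mathbf J}$. This follows from Harder's argument \cite{Ha}: outside such a substack, a bundle has a parabolic reduction for which the graded pieces of the unipotent radical, twisted by $-D$, have no $H^1$, and there a function equals its constant term. This substack is the quotient of a scheme of finite type by a connected linear group $B$. Summing the kernel over the diagonal, and using Lang's theorem and the trace formula, we find that $|B(\F_{q^n})|\tr\Theta$ is a Lefschetz function. Take $c(n)=|B(\F_{q^n})|c_0(n)$.
\end{proof}

\begin{corollary}\label{cor:fermat}
There are infinitely many primes $r\equiv1\pmod M$ such that $d_{\mathbf J}(n)\equiv d_{\mathbf J}\pmod r$ for all $\mathbf J$ and all $n\equiv1\pmod{r-1}$.
\end{corollary}

\begin{proof}
Consider the subring of $\Ql$ generated by the numbers $c_i$ and $\gamma_i^{\pm1}$ occurring in these Lefschetz functions, the inverses $c(1)^{-1}$, a primitive $M$-th root of unity, and $1/M$. It is finitely generated. So it maps to a number field, and hence onto $\F_r$ for infinitely many primes $r$. These primes are $1$ modulo $M$. In $\F_r$ each Lefschetz function has the same value at $n$ as at $1$.
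\end{proof}

\section{Congruences between parameters}\label{sec:congruences}

Call a finite subgroup $\Gamma\subset\Gh(\Fl)$ \emph{non-Eisenstein} if the $\Gamma$-module $\gh$ has no trivial composition factor. Such a subgroup lies in no proper parabolic.

\begin{lemma}\label{lem:groups}
There is a constant $C$, depending only on $G$, such that the following holds for $\ell>C$ and every non-Eisenstein $\Gamma\subset\Gh(\Fl)$. The group $\Gamma$ normalizes no nontrivial unipotent subgroup. Its centralizer is finite, of order divisible by no prime greater than $C$. It has no quotient of prime order greater than $C$.
\end{lemma}

\begin{proof}
The first claim follows from the Borel--Tits theorem. The centralizer is finite since $\gh^\Gamma=0$, and has no element of order $\ell$ by the first claim. A semisimple element of large prime order has a proper Levi subgroup as its centralizer, so it cannot commute with $\Gamma$.

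Embed $\Gh$ in $\GL_N$. By \cite[Theorem~0.2]{LP} there are normal subgroups $\Gamma_3\subset\Gamma_2\subset\Gamma_1$ of $\Gamma$ such that $\Gamma_3$ is an $\ell$-group, $\Gamma_2/\Gamma_3$ is abelian of order prime to $\ell$, $\Gamma_1/\Gamma_2$ is a product of simple groups of Lie type, and $[\Gamma:\Gamma_1]$ is bounded in terms of $N$. By the first claim $\Gamma_3=1$. The group $\Gamma$ permutes the weight spaces of $\Gamma_2$, so it acts on $\Gamma_2$ through a group of order at most $N!$. For a large prime $r$, the coinvariants of the $r$-part of $\Gamma_2$ are thus isomorphic to its invariants, which are trivial by the second claim. So a homomorphism $\Gamma\to\Z/r$ is trivial on $\Gamma_2$, then on $\Gamma_1$, and then on $\Gamma$.
\end{proof}

We now let $\lambda$ vary and keep the name $\sigma$ for its companions. A continuous homomorphism from a profinite group to $\Gh(\Ql)$ can be conjugated into $\Gh(\Zl)$ \cite[Theorem~4.8]{BHKT}. Let $\bar\sigma$ be a reduction of $\sigma$, with image $\Gamma$. Say that two homomorphisms are \emph{congruent} if their traces on every representation of $\Gh$ agree modulo $\lambda$.

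\begin{lemma}\label{lem:large}
If $\ell$ is large enough, then:
\begin{enumerate}
\item $\Gamma$ is non-Eisenstein;
\item $H^*(U_{\ell^j},\gh_{\bar\rho})=0$ for all $j\ge0$ and all $\bar\rho\colon\pi_1(U)\to\Gh(\Fl)$ congruent to $\sigma$;
\item every irreducible semistable parameter on $U$ congruent to $\sigma$ lies in $[\sigma]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each irreducible constituent $\tau$ of $\gh_\sigma$ is nontrivial, has determinant of finite order, and belongs to a compatible system. For large $\ell$ its reduction $\bar\tau$ is irreducible \cite[\S6.3]{BGP}. If $\tau$ has rank one, its order is prime to $\ell$ for large $\ell$. This proves (1).

It also shows that $H^0(\overline U,\bar\tau)$ and $H^0(\overline U,\tau)$ have the same dimension: both vanish if the rank is greater than one. Since $\overline U$ is affine, the cohomology of a lattice in $\tau$ is then torsion free, with reduction $H^*(\overline U,\bar\tau)$. The eigenvalues of $\Fr$ on $H^*(\overline U,\tau)$ are algebraic numbers independent of $\lambda$. None equals $1$, because $\tau$ is nontrivial and $H^1$ has positive weights. So for large $\ell$ the operator $\Fr^{\ell^j}-1=(\Fr-1)^{\ell^j}$ is invertible on $H^*(\overline U,\bar\tau)$. The $\bar\tau$ are the composition factors of $\gh_{\bar\rho}$, and (2) follows.

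For (3), there are finitely many irreducible semistable parameters, independently of $\lambda$. Each one outside $[\sigma]$ has a Frobenius trace differing from that of $\sigma$ by a fixed nonzero algebraic number.
\end{proof}

We can now make our choices. Since $|D|\ge2$ and $\operatorname{Pic}^0(X)(\F_q)$ is finite, there is a unit $u$ on $U$ with $\operatorname{ord}_vu\ne0$ for every $v\in D$. Let $r>q$ be a prime as in Corollary~\ref{cor:fermat}. Let $\ell$ be a prime factor of $(q^r-1)/(q-1)$, and let $\lambda$ be a place above it. Then $q$ has order $r$ modulo $\ell$, so $\ell>r$. We take $r$ larger than $C$, $|W|$ and all $|\operatorname{ord}_vu|$, and large enough for Lemma~\ref{lem:large} to apply. Choose $j\ge|D||\Delta|$ with $\ell^j\equiv1\pmod{r-1}$, and put $n=r\ell^j$. Then
\begin{equation}\label{eq:choices}
n\equiv1\pmod{r-1},\qquad q^n\equiv1\pmod{\ell^{j+1}}.
\end{equation}
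These choices remain fixed through section~\ref{sec:galois}.

\begin{lemma}\label{lem:congruent}
Let $U'$ be $U$, or $U_n$, or a connected cyclic \'etale cover of $U_n$ of $\ell$-power degree. Let $\rho\colon\pi_1(U')\to\Gh(\Zl)$ be congruent to $\sigma$.
\begin{enumerate}
\item We have $\bar\sigma(\pi_1(U'))=\Gamma$, and $\bar\rho=\iota\circ\bar\sigma$ for a trace-preserving embedding $\iota\colon\Gamma\to\Gh(\Fl)$ with non-Eisenstein image. There are finitely many such $\iota$ up to conjugacy.
\item If $g\in\Gh(\Ql)$ conjugates $\rho$ into $\Gh(\Zl)$, then $g\in\Gh(\Zl)$.
\item The parameter $\rho$ is irreducible, and $|S_\rho|$ is prime to $r\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equality of images follows from the last claim of Lemma~\ref{lem:groups}. By the Brauer--Nesbitt theorem the image of $\bar\rho$ is non-Eisenstein. Each of $\bar\rho$ and $\bar\sigma$ maps the kernel of the other to a normal unipotent subgroup of its image, so the kernels agree. By Lemma~\ref{lem:large}(2) and inflation, $H^1(\Gamma,\gh_\iota)=0$. So the conjugacy class of $\iota$ is open in $\operatorname{Hom}(\Gamma,\Gh)$, which gives finiteness.

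If (2) failed, $\rho$ would fix two distinct points of the building of $\Gh$ over some finite extension of $\mathbb{Q}_\ell$. It would then fix the segment between them, and $\bar\rho$ would lie in a proper parabolic. In (3), $\rho$ is irreducible because $\bar\rho$ is. By (2) and the vanishing of $\gh^{\iota(\Gamma)}$, the group $S_\rho$ embeds in the centralizer of $\iota(\Gamma)$.
\end{proof}

We will use the following consequence of the Schur--Zassenhaus theorem. Let $\Pi'$ be an open normal subgroup of $\Pi$, and let $\rho\colon\Pi'\to\Gh(\Ql)$ have a $\Pi$-invariant conjugacy class. If $|S_\rho|$ is finite and prime to $[\Pi:\Pi']$, then $\rho$ extends to $\Pi$, uniquely up to conjugacy. Indeed, extensions of $\rho$ are splittings of an extension of $\Pi/\Pi'$ by $S_\rho$.

Let $\mathcal B$ be the finite set of semistable parameters $\pi_1(U_n)\to\Gh(\Ql)$ congruent to $\sigma_n$. The group $\Z/r=\operatorname{Gal}(\F_{q^n}/\F_{q^{n/r}})$ acts on $\mathcal B$.

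\begin{proposition}\label{prop:fixed}
Restriction to $U_n$ is a bijection from $[\sigma]$ to the set of fixed points of $\Z/r$ on $\mathcal B$.
\end{proposition}

\begin{proof}
Let $\rho\in\mathcal B$ be fixed, with reduction $\iota\circ\bar\sigma$. It extends to a parameter $\rho'$ on $U_{n/r}=U_{\ell^j}$, which takes values in $\Gh(\Zl)$ by Lemma~\ref{lem:congruent}(2). The homomorphisms $\bar\rho'$ and $\iota\circ\bar\sigma$ agree on $\pi_1(U_n)$, which surjects onto $\Gamma$. So they differ by a homomorphism from $\Z/r$ to the centralizer of $\iota(\Gamma)$, and are equal.

By Lemma~\ref{lem:large}(2), $\iota\circ\bar\sigma$ has a lift $\rho_0$ on $U$, and its lifts on $U$ and on $U_{\ell^j}$ are unique up to conjugacy. Thus $\rho_0$ restricts to $\rho'$. It is irreducible, semistable and congruent to $\sigma$, so it lies in $[\sigma]$. This proves surjectivity. Injectivity holds because $\rho$ determines $\iota$ up to conjugacy, and $\iota$ determines $\rho_0$.
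\end{proof}

Put
\[
d_{\mathbf J}(\mathcal B)=\sum_{\rho\in\mathcal B}\dim A_{\mathbf J}(n)_\rho,\qquad e_{\mathbf J}(\mathcal B)=\sum_{\rho\in\mathcal B}e_{\mathbf J}(\rho).
\]

\begin{corollary}\label{cor:modr}
We have $d_{\mathbf J}(\mathcal B)\equiv d_{\mathbf J}$ and $e_{\mathbf J}(\mathcal B)\equiv e_{\mathbf J}$ modulo $r$.
\end{corollary}

\begin{proof}
The group $\Z/r$ acts on $X_n$ and fixes each place of $D$. By transport of structure, the terms of both sums are constant on its orbits. The subset $[\sigma_n]\subset\mathcal B$ is stable and contains all the fixed points, so $d_{\mathbf J}(\mathcal B)\equiv d_{\mathbf J}(n)$. Now apply Corollary~\ref{cor:fermat}. The second congruence follows from Proposition~\ref{prop:fixed} and \eqref{eq:eJn}.
\end{proof}

\section{Smith theory for a ramified cyclic cover}\label{sec:smith}

Let $m=\ell^i$ with $1\le i\le j+1$, and let $X'\to X_n$ be the cover obtained by adjoining an $m$-th root of $u$. By \eqref{eq:choices} it is cyclic of degree $m$; let $\theta$ generate its Galois group. It is \'etale over $U_n$ and totally ramified along $D$. Let $U'$ be the preimage of $U_n$. In this section and the next, $F$ denotes the function field of $X_n$.

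\begin{proposition}\label{prop:smith}
The sum $\sum'_{\mathbf J}a_{\mathbf J}(m)\,d_{\mathbf J}(\mathcal B)$ is the number of parameters $\pi_1(U_n)\to\Gh(\Ql)$ which are congruent to $\sigma_n$ and whose inertia groups have images of order dividing $m$.
\end{proposition}

We prove this after three lemmas. Let $\cO$ be the ring of integers in a sufficiently large finite extension of $\mathbb{Q}_\ell$, with residue field $k$. Let $\T$ be the spherical Hecke algebra of $U_n$ over $\cO$, and let $\xi\colon\T\to k$ be the character defined by $\bar\sigma$. Define $\T'$ and $\xi'$ in the same way for $U'$. For a set $\mathcal Y$, we write $\cO[\mathcal Y]$ and $k[\mathcal Y]$ for the finitely supported functions.

\begin{lemma}\label{lem:idempotent}
Let $\mathcal Y=G(F)\backslash G(\mathbb{A})/K$, where $K$ is parahoric along $D$ and $G(O_w)$ elsewhere. There is $\epsilon\in\T$ with $\xi(\epsilon)=1$ which acts on $\cO[\mathcal Y]$ as a projector onto the localization of the cusp forms at $\ker\xi$. In particular $\epsilon k[\mathcal Y]$ is the generalized $\xi$-eigenspace, and it is finite dimensional. The same holds on $X'$.
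\end{lemma}

\begin{proof}
Let $(\widehat M,\rho_M)$ be one of the pairs in (E), and put $Z=Z(\widehat M)^\circ$. Evaluation on $\rho_Mz^{\deg}$ gives a homomorphism $h$ from $\T$ to the coordinate ring of $Z$ over $\Zl$. This ring is integral over $h(\T)$. Indeed, for each character $\mu$ of $Z$, a unit multiple of $\mu^{\deg w}$ is an eigenvalue of $\Fr_w$ in some representation of $\Gh$.

If $\ker h\subset\ker\xi$, then $\xi$ extends to a point $\bar z\in Z(\Fl)$. By Chebotarev's theorem $\bar\rho_M\bar z^{\deg}$ is then congruent to $\sigma$. This is impossible, since it acts trivially on $\operatorname{Lie}Z$. Multiplying over the finitely many pairs, we find $t\in\T$ with $\xi(t)\ne0$ which sends $\cO[\mathcal Y]$ into the cusp forms. These form a finite $\cO$-module. So some multiple $t'$ of $t$, with $\xi(t')=1$, acts on them as the projector onto the localization. Take $\epsilon=t'^2$.
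\end{proof}

Let $\mathcal Y'$ be the set of isomorphism classes of $G$-bundles on $X'$, and let $\mathcal Y^{\mathrm{eq}}$ be the set of isomorphism classes of $\langle\theta\rangle$-equivariant $G$-bundles. An equivariant bundle descends to $U_n$, so $\T$ acts on functions on $\mathcal Y^{\mathrm{eq}}$. The next lemma is a case of the dictionary between equivariant and parahoric bundles; see \cite{PR}.

\begin{lemma}\label{lem:equivariant}
The generalized $\xi$-eigenspace in $k[\mathcal Y^{\mathrm{eq}}]$ has dimension $\sum'_{\mathbf J}a_{\mathbf J}(m)\,d_{\mathbf J}(\mathcal B)$.
\end{lemma}

\begin{proof}
Let $O'_v$ be the completed local ring of $X'$ above $v\in D$. Choose a uniformizer $\varpi$ with $\theta\varpi=\zeta\varpi$ for a root of unity $\zeta$. Since $m$ is prime to $p$, equivariant bundles on $O'_v$ are classified by the conjugacy classes of elements of order dividing $m$ in $G(k_v)$. Such an element is geometrically conjugate into $T[m]\subset T(k_v)$ and has connected centralizer. By Lang's theorem the classes are therefore represented by $\nu(\zeta)$, with $\nu\in(\Lambda/m\Lambda)/W$.

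Over the fraction field this cocycle is the coboundary of $\varpi^\nu$. The group of automorphisms of the local equivariant bundle is the stabilizer $K_\nu\subset G(F_v)$ of the point $\nu/m$ of the apartment. So the generic fiber of an equivariant bundle descends to a locally trivial $G$-torsor over $F$, which is trivial by the Hasse principle for split groups. It follows that $\mathcal Y^{\mathrm{eq}}$ is the disjoint union, over tuples $(\nu_v)_{v\in D}$, of the double coset sets with level $K_{\nu_v}$ at $v\in D$ and $G(O_w)$ elsewhere.

Choose $\nu$ so that its stabilizer modulo $m$ is $W_J$. Then $\alpha(\nu/m)\in\Z$ for $\alpha\in J$. As $G$ is adjoint, a translation by $\Lambda$ moves $\nu/m$ to a point whose stabilizer in $\Lambda\rtimes W$ is exactly $W_J$. Hence $K_\nu$ is a parahoric whose Weyl group is conjugate to $W_J$. There are $a_J(m)$ such classes $\nu$. The lemma follows from Lemma~\ref{lem:idempotent}, (P) and \eqref{eq:decomposition}.
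\end{proof}

Because $\ell$ divides $q^n-1$, bundles can have automorphisms of order $\ell$. Call a point of $\mathcal Y'$ or $\mathcal Y^{\mathrm{eq}}$ \emph{good} if its automorphism group has order prime to $\ell$.

\begin{lemma}\label{lem:good}
Every finite dimensional Hecke-stable subspace $A$ of $k[\mathcal Y']$ or $k[\mathcal Y^{\mathrm{eq}}]$ consists of functions supported on good points.
\end{lemma}

\begin{proof}
We treat $\mathcal Y^{\mathrm{eq}}$; the other case is the same with the trivial group in place of $\langle\theta\rangle$. Suppose that some bundle in the support of $A$ has an automorphism of order $\ell$. It is \'etale locally conjugate to a constant element $t\in T(\F_{q^n})$, whose centralizer is a proper Levi subgroup $L$. Any pair $(\mathcal E,g)$, with $g$ an automorphism locally conjugate to $t$, determines an $L$-bundle $\mathcal E_L$ on $X'$, namely the bundle of trivializations carrying $g$ to $t$.

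Fix a place $w$ of $U_n$. The modifications of $\mathcal E$ at $w$ which are stable under $g$ are the modifications of $\mathcal E_L$. This follows from the Iwasawa decomposition, since $\alpha(t)-1$ is a unit for every root $\alpha$ outside $L$. Fix a nonzero central cocharacter $\mu$ of $L$ and a positive definite $W$-invariant rational form on $\Lambda$. Using a rational multiple of a character of $L$, define $\deg(\mathcal E,g)$ so that a modification of $\mathcal E_L$ at $w$ of type $\nu$ changes the degree by $(\mu,\nu)$.

Among the finitely many pairs $(\mathcal E,g)$ with $\mathcal E$ in the support of $A$, take one of maximal degree. Choose $f\in A$ with $f(\mathcal E)\ne0$. Let $(\mathcal E_1,g)$ be its modification of type $\mu$, and let $h$ be the characteristic function of the double coset of $-\mu$ at $w$. In characteristic $\ell$, only the $g$-stable modifications of $\mathcal E_1$ contribute to $(hf)(\mathcal E_1)$. They have types $\nu\in W(-\mu)$ and degrees
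\[
\deg(\mathcal E,g)+(\mu,\mu)+(\mu,\nu).
\]
By the Cauchy--Schwarz inequality this exceeds the maximum unless $\nu=-\mu$, and the only modification of that type is $\mathcal E$. So $(hf)(\mathcal E_1)=f(\mathcal E)\ne0$. This contradicts maximality, because $hf\in A$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smith}]
Let $A'\subset\cO[\mathcal Y']$ be the direct summand given by Lemma~\ref{lem:idempotent}. The character $\xi'$ is $\theta$-invariant. Replacing the projector by the product of its conjugates, we may take it in $\T'^\theta$. We compute the trace of $\theta$ on $A'$ in two ways.

By Theorem~\ref{thm:unramified} and Lemma~\ref{lem:congruent}(3), the trace is the number of $\theta$-invariant unramified parameters on $X'$ congruent to $\sigma$. Each of them extends uniquely to $\pi_1(U_n)$. The extension is again congruent to $\sigma$, because traces modulo $\lambda$ depend only on the prime-to-$\ell$ part of an element, and this part lies in $\pi_1(U')$. So the trace is the number of parameters in the statement.

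On the other hand, $A'$ is a finite direct summand of a permutation module for a cyclic $\ell$-group. It is therefore a permutation module, and the trace of $\theta$ is the dimension of its Brauer quotient $\Br(A')$. The Brauer quotient of $\cO[\mathcal Y']$ is $k[\mathcal Y'^\theta]$. An element of $\T'^\theta$ acts on it by extending a function by zero, applying the operator, and restricting. The subspace $\Br(A')$ is the generalized $\xi'$-eigenspace. It consists of restrictions of functions in $A'\otimes k$, so it is supported on good points by Lemma~\ref{lem:good}.

Forgetting the equivariant structure identifies the good points of $\mathcal Y^{\mathrm{eq}}$ with the good points of $\mathcal Y'^\theta$. Indeed, for an equivariant bundle we have $|\Aut(\mathcal E)^\theta|\equiv|\Aut(\mathcal E)|\pmod\ell$. Conversely, a good $\theta$-invariant bundle has a unique equivariant structure up to isomorphism, by the Schur--Zassenhaus theorem. Call this common set $\mathcal Y^\circ$. An automorphism of order $\ell$ permutes the good modifications of a bundle freely. So $k[\mathcal Y^\circ]$ is Hecke-stable in both $k[\mathcal Y'^\theta]$ and $k[\mathcal Y^{\mathrm{eq}}]$.

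Let $\br\colon\T'^\theta\to\T\otimes k$ be restriction of functions to the $\theta$-fixed subgroup of the adelic group. At a point of $\mathcal Y^\circ$, the group $\langle\theta\rangle$ acts on the modifications, and only the fixed ones contribute in characteristic $\ell$. So $h\in\T'^\theta$ acts on $k[\mathcal Y^\circ]$ as $\br(h)$.

It remains to compare characters. The algebra $\T'^\theta$ is spanned by sums over $\theta$-orbits of characteristic functions of double cosets. Nontrivial orbits are killed by both $\br$ and $\xi'$. An invariant double coset gives a product of elements $\prod_{w'\mid w}1_{\mu,w'}$, and $\br$ sends such an element to $1_{\mu,w}$. In particular $\br$ is surjective. Since $q_w\equiv1\pmod\ell$, the Satake transform gives
\[
\xi(1_{\mu,w})=(q_w^{1/2})^{\sum_{\alpha>0}\langle\alpha,\mu\rangle}\sum_{\nu\in W\mu}\nu(\bar s_w),
\]
where $\bar s_w\in\widehat T(\Fl)$ is the Frobenius class. If $w'$ has residue degree $f$ over $w$, then $f$ is a power of $\ell$, and so $\xi'(1_{\mu,w'})=\xi(1_{\mu,w})^f$. Thus $\xi'=\xi^{(m)}\circ\br$ on $\T'^\theta$, where $\xi^{(m)}$ is the character with $\xi^{(m)}(1_{\mu,w})=\xi(1_{\mu,w})^m$.

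Raising the values of functions to the $m$-th power identifies the generalized eigenspaces of $\xi$ and $\xi^{(m)}$ in $k[\mathcal Y^{\mathrm{eq}}]$. Both lie in $k[\mathcal Y^\circ]$ by Lemma~\ref{lem:good}. So the second one is $\Br(A')$, and Lemma~\ref{lem:equivariant} gives its dimension.
\end{proof}

\section{Counting parameters via degeneration of tame monodromy}\label{sec:galois}

Every parameter congruent to $\sigma_n$ is tame, since its reduction is tame by Lemma~\ref{lem:congruent}. For $v\in D$, fix a generator $\gamma_v$ of tame inertia and an arithmetic Frobenius element.

\begin{proposition}\label{prop:galois}
For $v\in D$, let $y_v\in\widehat T[m]$ have centralizer $\widehat L_{J_v}$. The number of parameters $\rho\colon\pi_1(U_n)\to\Gh(\Ql)$ congruent to $\sigma_n$, with $\rho(\gamma_v)$ conjugate to $y_v$ for all $v\in D$, is $e_{\mathbf J}(\mathcal B)$.
\end{proposition}

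We express both numbers as intersection numbers which depend only on special fibers. Let $Q$ be the cardinality of the residue field of $X_n$ at $v$, and put
\[
\Loc_v=\{(\varphi,\gamma)\in\Gh\times\Gh:\varphi\gamma\varphi^{-1}=\gamma^Q\}.
\]
This is a flat local complete intersection over $\cO$, of relative dimension $\dim\Gh$ \cite{DHKM,Zhu}. Put $\Loc=\prod_{v\in D}\Loc_v$. By (W2), the point defined by an irreducible global parameter is a smooth point of the generic fiber, at which the defining equation is a submersion.

Fix one of the finitely many $\bar\rho=\iota\circ\bar\sigma$ on $U_n$. Its centralizer $\bar S$ has order prime to $\ell$, and we lift it to $\Gh(\cO)$. Let $R$ be the universal deformation ring of $\bar\rho$, on which $\bar S$ acts. The representatives of the universal deformation form a torsor under a pro-$\ell$ group, so one of them is $\bar S$-equivariant. It defines an $\bar S$-equivariant morphism $i\colon\operatorname{Spec}R\to\Loc$.

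\begin{lemma}\label{lem:deformation}
The ring $R$ is finite and flat over $\cO$, with reduced generic fiber, and $i$ has finite Tor-dimension. The $\bar S$-orbits of $\Ql$-points of $R$ correspond to the parameters $\rho$ lifting $\bar\rho$, and the stabilizers are the groups $S_\rho$.
\end{lemma}

\begin{proof}
Suppose $R\otimes k$ is not Artinian. Then there is a nonconstant deformation $\rho$ over $k'[[t]]$ for some finite extension $k'$ of $k$. By de Jong's conjecture, proved by Gaitsgory for $\ell>2$ \cite{Ga}, the geometric fundamental group has finite image under $\rho$. So some power of Frobenius maps to an element which is central in the image and trivial modulo $t$. This element is trivial, since $H^0(U_n,\gh_{\bar\rho})=0$. Thus $\rho$ has finite image. The kernel of reduction on this image is a normal unipotent subgroup of an irreducible group, so it is trivial by the Borel--Tits theorem. Hence $\rho$ is a deformation of $\iota$. It is constant because $H^1(\Gamma,\gh_\iota)=0$, a contradiction.

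Let $R^{\mathrm{loc}}$ be the completed local ring of $\Loc$ at $\bar\rho$. Consider deformations of $\bar\rho$ with a framing at each place of $D$. Their tangent and obstruction spaces relative to $R^{\mathrm{loc}}$ are $H^1_c$ and $H^2_c$ of $U_n$ with coefficients in $\gh_{\bar\rho}$, as in \cite[\S2.2]{CHT}. We have $H^0_c=0$. The group $H^3_c$ is dual to $H^0(U_n,\gh_{\bar\rho}^\vee(1))$, which vanishes since $q^n\equiv1\pmod\ell$ and $\iota(\Gamma)$ is non-Eisenstein. The Euler characteristic is zero, so $h^1_c=h^2_c=:h$. Setting the framing variables to zero, we obtain $R$ as a quotient of $R^{\mathrm{loc}}[[x_1,\dots,x_h]]$ by $h+|D|\dim\Gh$ elements. Together with a uniformizer of $\cO$, these form a system of parameters in a Cohen--Macaulay ring, and hence a regular sequence. This gives flatness and finite Tor-dimension.

The generic fiber is reduced by (W1). The last statement follows from Lemma~\ref{lem:congruent}(2).
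\end{proof}

Let $P=\widehat P_J$, with unipotent radical $P^u$ and nilradical $\mathfrak n$. Let $y\in\widehat T(\cO)$ be central in $\widehat L_J$, with $y^m=1$. Then $y^Q=y$, and $y$ is trivial modulo $\lambda$. Consider the smooth $\cO$-scheme
\[
Z_y=\Gh\times^P(P\times yP^u),
\]
its proper map $\operatorname{pr}$ to $\Gh\times\Gh$, and the map
\[
\kappa\colon Z_y\to\Gh\times^PP^u,\qquad(\varphi,\gamma)\mapsto\varphi\gamma\varphi^{-1}\gamma^{-Q}.
\]
Let $\cO_1$ be the structure sheaf of the identity section of $\Gh\times^PP^u$, and put
\[
\mathcal A_{J,y}=R\operatorname{pr}_*L\kappa^*\cO_1.
\]
This is a bounded coherent equivariant complex with cohomology supported on $\Loc_v$. By d\'evissage it defines a class in the Grothendieck group of equivariant coherent sheaves on $\Loc_v$. By base change, \emph{its derived reduction modulo $\lambda$ does not depend on $y$}.

\begin{lemma}\label{lem:local}
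Let $\rho$ be an irreducible tame parameter on $U_n$, and let $x\in\Loc_v(\Ql)$ be its restriction at $v$. Consider the derived fiber at $x$ of the class of $\mathcal A_{J,y}$, as a virtual representation of $S_\rho$.
\begin{enumerate}
\item Suppose $y$ has centralizer $\widehat L_J$. The fiber is the trivial representation if $\rho(\gamma_v)$ is conjugate to $y$, and is zero otherwise.
\item Suppose $y=1$. The fiber is $\sum_a(-1)^aH^a(Y_{v,J}(\rho))$ if $\rho$ is semistable, and is zero if $\rho(\gamma_v)$ is not unipotent.
\end{enumerate}
\end{lemma}

\begin{proof}
We work over $\Ql$. In case (1), $yP^u$ is the $P$-conjugacy class of $y$. So the preimage of the identity section under $\kappa$ is $\Gh\times^{\widehat L_J}\widehat L_J$. It is smooth of the expected dimension $\dim\Gh$, so there is no higher Tor. It embeds in $\Loc_v$ as the closed subscheme where $\gamma$ is conjugate to $y$. If this subscheme contains the smooth point $x$, it coincides with $\Loc_v$ near $x$ for dimension reasons. This proves (1).

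In case (2) the vanishing is clear from the support. Let $\rho$ be semistable and write $x=(\varphi,\exp N)$, with Jordan decomposition $\varphi=\varphi_s\varphi_u$. The curve $t\mapsto(\varphi_s\varphi_u^t,\exp N)$ lies in $\Loc_v$ and is fixed by $S_\rho$. It consists of smooth points, because (W2) only concerns the eigenvalues of $\varphi$ on the centralizer of $N$. The class of the fiber is constant along this curve, so we may assume that $\varphi$ is semisimple.

The scheme $Y=\operatorname{pr}^{-1}(x)$ is then smooth, and equals $Y_{v,J}(\rho)$. Indeed, it is cut out of the smooth scheme $(\Gh/P)^\varphi$ by the section $N$ of the $Q$-eigenbundle of $\varphi$ in $\gh/\mathfrak n$. This section is transverse to zero by (W3).

Choose an $S_\rho$-stable space of functions on $\Gh\times\Gh$ which vanish at $x$ and give local coordinates on $\Loc_v$. Together with $\log\kappa$, they define a section of the vector bundle $\mathfrak n\oplus T_x\Loc_v$ on $Z_1$, whose zero scheme near $Y$ is $Y$. The fiber we want is the Euler characteristic of its Koszul complex along $Y$. The homology sheaves of that complex are the exterior powers of the dual of the excess bundle $\mathcal N$. In equivariant $K$-theory we have $[T_x\Loc_v]=[\gh]$ and $[TZ_1]=[\gh]+[\mathfrak n]$. Therefore
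\[
[\mathcal N]=[\mathfrak n]+[T_x\Loc_v]-[TZ_1]+[TY]=[TY].
\]
The fiber is thus $\sum_{a,b}(-1)^{a+b}H^b(Y,\Omega^a_Y)$, which equals $\sum_a(-1)^aH^a(Y)$ by Hodge theory.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:galois}]
For an equivariant coherent class $c$ on $\Loc$, let $I(c)$ be the $\cO$-rank of the $\bar S$-invariants of $Li^*c$. This is defined by Lemma~\ref{lem:deformation}. The schemes $\operatorname{Spec}R$ and $\Loc$ are flat over $\cO$, and $|\bar S|$ is invertible in $\cO$. So $I(c)$ is also the dimension of the invariants of the corresponding pullback on special fibers. Hence
\[
I\bigl(\boxtimes_v\mathcal A_{J_v,y_v}\bigr)=I\bigl(\boxtimes_v\mathcal A_{J_v,1}\bigr).
\]
On the generic fiber, $I(c)$ is the sum over the lifts $\rho$ of $\bar\rho$ of the dimension of the $S_\rho$-invariants in the derived fiber of $c$. By Lemma~\ref{lem:local}, the left side counts the lifts with monodromy $(y_v)$. The right side is the sum of $e_{\mathbf J}(\rho)$ over the semistable lifts, since the Lefschetz number of an automorphism of finite order is the Euler characteristic of its fixed locus. Now sum over $\bar\rho$.
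\end{proof}

\section{Consequences about multiplicities of cusp forms}\label{sec:consequences}

\begin{proof}[Proof of Theorem~\ref{thm:polynomial}]
The conjugacy classes of elements of order dividing $m$ in $\Gh(\Ql)$ are the $W$-orbits in $\widehat T[m]$, and $a_J(m)$ of them have centralizer conjugate to $\widehat L_J$. So Propositions~\ref{prop:smith} and~\ref{prop:galois} show that the polynomial
\[
{\sum_{\mathbf J}}'a_{\mathbf J}(t)\bigl(d_{\mathbf J}(\mathcal B)-e_{\mathbf J}(\mathcal B)\bigr)
\]
vanishes at $t=\ell,\ell^2,\dots,\ell^{j+1}$. Its degree is at most $|D||\Delta|\le j$, so it is zero.

Take $r$ larger than the denominators of the $a_{\mathbf J}$. By Corollary~\ref{cor:modr}, the polynomial $\sum'_{\mathbf J}a_{\mathbf J}(t)(d_{\mathbf J}-e_{\mathbf J})$ vanishes modulo $r$. By Lemma~\ref{lem:independent} it does not depend on $r$ or $\lambda$. Since infinitely many $r$ are available, it is zero.
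\end{proof}

To evaluate the identity at $t=-1$, we use the Springer correspondence.

\begin{lemma}\label{lem:springer}
Let $\rho$ be irreducible and semistable, and let $z\in S_\rho$. There is a linear form on the class functions on $W$ which takes the value $\chi(Y_{v,J}(\rho)^z)$ on $\Ind_{W_J}^W1$ for every $J$, and the value $1$ on $\sgn$.
\end{lemma}

\begin{proof}
We may assume $z\in\widehat T$. Its centralizer $\Gh_z$ is connected, because $\Gh$ is simply connected. It contains $s_v$, and its Lie algebra contains $N_v$. Let $W_z$ be its Weyl group and $\mathcal S$ the Springer fiber of $N_v$ for $\Gh_z$. Normalize the action of $W_z$ on $H^*(\mathcal S)$ to be trivial on $H^0$. It commutes with $s_v$. Consider the linear form
\[
E\longmapsto\sum_a(-1)^a\tr\bigl(s_v,(E\otimes\sgn\otimes H^a(\mathcal S))^{W_z}\bigr).
\]
Its value on $\sgn$ is $1$, since $H^*(\mathcal S)^{W_z}=H^0(\mathcal S)$.

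The fixed locus of $z$ on $\Gh/\widehat P_J$ is a disjoint union of partial flag varieties of $\Gh_z$, indexed by $w\in W_z\backslash W/W_J$. The corresponding parabolics have Weyl groups $W_z\cap wW_Jw^{-1}$. By \cite{BMa}, the locus in such a variety where $N_v$ lies in the nilradical has as its cohomology the sign-isotypic part of $H^*(\mathcal S)$ for that Weyl group, up to an even shift and compatibly with $s_v$. The claim for $\Ind_{W_J}^W1$ follows from Mackey's formula and the Lefschetz formula for the semisimple element $s_v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\pi$ be a cuspidal representation with Iwahori-fixed vectors at every place and with the Hecke eigenvalues of $\sigma$ at almost all places. By local-global compatibility and compatibility with parabolic induction \cite{GL}, each $\pi_v$ is a subquotient of the unramified principal series with parameter $s_v$.

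We first reduce to the case $|D|\ge2$. At a place $w\notin D$ this principal series is unitary by purity, and is irreducible because $\Gh$ is simply connected \cite{Ka}. So adding $w$ to $D$ multiplies the dimension in (2) by $|W|$. It also multiplies the formula by $|W|$. Indeed $N_w=0$, and the commuting elements $s_w$ and $z$ lie in a common maximal torus, so $\chi(Y_w(\rho)^z)=|W|$. Statement (1) does not depend on $D$.

Assume then that $|D|\ge2$. Comparing the coefficients of $t^{|D||\Delta|}$ in Theorem~\ref{thm:polynomial} gives $d_{\mathbf J}=e_{\mathbf J}$ for $\mathbf J=(\varnothing,\dots,\varnothing)$. This is (2).

For (1), put $t=-1$ and multiply the identity by $(-1)^{|D||\Delta|}$. By \eqref{eq:aJ},
\[
(-1)^{|\Delta|}{\sum_J}'a_J(-1)\Ind_{W_J}^W1=\sgn=\sum_{J\subset\Delta}(-1)^{|J|}\Ind_{W_J}^W1.
\]
By Lemma~\ref{lem:springer}, each $\rho\in[\sigma]$ contributes $1$ to the right side of the identity. By (P) and the linear independence of the induced characters, the left side becomes $\sum_{\mathbf J}(-1)^{\sum_v|J_v|}d_{\mathbf J}$, summed over all tuples of subsets of $\Delta$. This alternating sum is the multiplicity of the sign character of the product of the finite Hecke algebras at $D$, in the eigenspace of Iwahori level. In the principal series at $v$ the sign character occurs exactly once, namely in $\pi_v(\sigma)$. So the left side is the multiplicity of $\pi(\sigma)$.
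\end{proof}

\begin{remark}
Suppose that at each $v\in D$ the generic representation is the only member of the local packet with Iwahori-fixed vectors. Then the copies of $\pi(\sigma)$ given by part (1) account for the whole dimension in part (2). In this case Theorem~\ref{thm:main} gives the full multiplicity formula at Iwahori level for the near equivalence class of $\pi(\sigma)$.
\end{remark}

\end{document}
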